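# Close local fields at the optimal level, and the depth of Fargues–Scholze parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G be a split reductive group. We prove that over two m-close local fields the Fargues–Scholze correspondences for G agree on all representations of depth less than m. This proves a conjecture of Gan, Harris and Sawin. We also prove that the depth of a Fargues–Scholze parameter never exceeds the depth of the representation. Neither result restricts the residue characteristic.

## 1. Results

Let F be a nonarchimedean local field with ring of integers O, uniformizer ϖ and residue field 𝔽_q of characteristic p. Let 𝓘_F^s ⊂ W_F be the ramification groups in upper numbering. Let G be a split connected reductive group over ℤ.

Fix a prime ℓ ≠ p and a square root of q. Representations have coefficients in $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. Fargues and Scholze [FS] attach a semisimple parameter φ_π: W_F → Ĝ to each irreducible smooth representation π of G(F).

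**Theorem A.** *If π has a nonzero vector fixed by a Moy–Prasad subgroup G(F)_{a,s} with s > 0, then φ_π is trivial on 𝓘_F^s. In particular, depth(φ_π) ≤ depth(π).*

Now let F′ be m-close to F. That is, fix a uniformizer ϖ′ and a ring isomorphism O/ϖ^m ≅ O′/ϖ′^m sending ϖ to ϖ′. Deligne [De] constructed an isomorphism

$$\mathrm{Del}:W_F/\mathcal I_F^m\cong W_{F'}/\mathcal I_{F'}^m .$$

Let Iw_m be the m-th congruence subgroup of the standard Iwahori subgroup Iw. Extending work of Kazhdan, Howe and Lemaire, Ganapathy [Ga, §3] constructed an algebra isomorphism

$$\mathrm{Kaz}:\mathcal H(G(F),\mathrm{Iw}_m)\cong \mathcal H(G(F'),\mathrm{Iw}'_m).$$

It gives a bijection π ↦ π′ between the irreducible representations with fixed vectors under these subgroups. These are the representations of depth less than m.

**Theorem B.** *For all m-close fields F, F′ and every π of depth less than m, the parameters φ_π and φ_{π′}∘Del are Ĝ-conjugate.*

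When one field is p-adic and the other has characteristic p, this is the close fields conjecture of Gan, Harris and Sawin [GHS, Conjecture 11.7]; see also the remarks after Theorem B of [LH1]. Here we use that the constructions of [FS] and [GL] agree in characteristic p [LH2]. For example, over a p-adic field of absolute ramification index e, the correspondence in depth less than e is the Genestier–Lafforgue correspondence over 𝔽_q((t)).

Takata [Ta] showed for GL_N that Kazhdan's transfer realizes base change along sufficiently ramified cyclic extensions. Theorem B gives this, for semisimple parameters, for all split groups and with no Galois hypothesis.

**Corollary C.** *Let E/F be a totally ramified APF extension, finite or infinite, with first ramification break i(E/F). Let L be E in the finite case and the field of norms of E/F otherwise. Suppose m ≤ (p−1)i(E/F)/(2p), and regard L and F as m-close through the norm. Then the transfer π_L of any π of depth less than m satisfies φ_{π_L} = φ_π|_{W_E}.*

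### Earlier work

For general groups, the best previous result towards Theorem B is due to Li-Huerta [LH1], who treats quasi-split groups. He requires the fields to be d-close for an unspecified d ≥ m. He obtains the full comparison with $\overline{\mathbb F}_\ell$-coefficients, but with $\overline{\mathbb Q}_\ell$-coefficients only on wild inertia. For GL_N and GSp₄, compatibility of the classical correspondence for sufficiently close fields is treated in [Ga], and for GL_N also in [ABPS1]. Theorem B gives conjugacy on the whole Weil group, with characteristic-zero coefficients, at d = m.

Theorem A was known over function fields [GL, §8], for GL_N (see [ABPS2]), and in depth zero [DL]. Cotner and Feng [CF] proved equality of depths for tame groups when p does not divide the order of the Weyl group. Theorem A is new for p-adic fields at the remaining primes, where the inequality can be strict already for SL_N [ABPS2].

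### Method

A local shtuka between two trivial bundles is a meromorphic map from the Fargues–Fontaine curve to G. We say that two such maps, for F and F′, match if their values lie in corresponding Kazhdan double cosets at every point. The maps matching a given one form a nonempty acyclic stack. This identifies the cohomology of the two shtuka spaces, and then their excursion operators.

The argument borrows three ideas: the detection of ramification by discs (Krasner and Abbes–Saito; it is also used in [GL]), the unobstructedness of genus-zero curves in homogeneous varieties, and the connectedness of spaces of rational maps (Beilinson–Drinfeld, Gaitsgory).

## 2. Conventions

Fix a split maximal torus T and opposite maximal unipotent subgroups U^±. Fix m-close fields F, F′, a point a ∈ X_*(T)⊗ℝ, and a real number 0 < s ≤ m. Put K = G(F)_{a,s}. Primes denote the corresponding objects for F′. We allow F′ = F with the identity isomorphism, and then s is arbitrary.

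All v-stacks are over $k=\overline{\mathbb F}_q$. The letter C denotes an algebraically closed complete valued field over k with value group ℝ_{>0}. A condition holds *pointwise* if it holds at all rank-one geometric points. It is *closed* if it cuts out a closed subset of the Berkovich space of every affinoid test object. Closedness can be checked v-locally.

Let 𝔬 be the ring of integers of ℚ_ℓ(√q). Sheaves have coefficients in Λ = 𝔬/ℓⁿ. Call a map f *acyclic* if, after every base change, 𝒜 → Rf_*f^*𝒜 is an isomorphism for all 𝒜 ∈ D⁺_ét. We use three standard facts.

**(A1)** Acyclicity is stable under composition and is v-local on the target. A stack is acyclic if it has a v-cover all of whose Čech terms are acyclic. In particular, the quotient of an acyclic sheaf by an acyclic group is acyclic.

**(A2)** The closed unit disc 𝔹 is acyclic. Hence a sheaf N is acyclic if there is a homotopy 𝔹×N → N from the identity to a constant map.

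**(A3)** A qcqs map with acyclic fibres over all Spa(C,C⁺) is acyclic. This follows from qcqs base change [Sc, Proposition 17.6].

## 3. Double cosets over valued fields

Let L/F and L′/F′ be algebraically closed complete fields with value group ℝ_{>0} and |ϖ| = |ϖ′|. Put 𝔞 = {c : |c| ≤ |ϖ|^s}. An *identification* of L with L′ consists of

- a ring isomorphism O_L/𝔞 ≅ O_{L′}/𝔞′, written c ≡ c′, and
- a norm-preserving group isomorphism L^×/(1+𝔞) ≅ L′^×/(1+𝔞′), written c ∼ c′,

such that c ∼ c′ and |c| ≤ 1 imply c ≡ c′. We put 0 ∼ 0, and read ∼ as "matches". Congruent units match.

Choose t_a ∈ T(L) with |χ(t_a)| = |ϖ|^{−χ(a)} for all characters χ, and choose t′_a ∼ t_a. Put

$$P(L)=t_aG(O_L)t_a^{-1},\qquad K(L)=G(L)_{a,s}=t_a\ker\big(G(O_L)\to G(O_L/\mathfrak a)\big)t_a^{-1}.$$

Then K(L)∩G(F) = K. We get an isomorphism P(L)/K(L) ≅ P(L′)/K(L′), independent of the choices, which we also write as ≡. Define g ∼ g′ to mean

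$$g=k_1tk_2,\quad g'=k_1't'k_2',\qquad k_i\equiv k_i'\text{ in }P,\quad t\sim t'\text{ in }T.$$

For a pair w = (w₁,w₂) of Weyl representatives in G(ℤ), let Ω_w = w₁U⁻TU⁺w₂. The *coordinates* of g = w₁u⁻tu⁺w₂ are the root coordinates u_α of u^± and the values t_i on t of a basis of characters. Put

$$\Omega_w^+(L)=t_a\,w_1U^-(O_L)\,T^+\,U^+(O_L)w_2\,t_a^{-1},\qquad T^+=\{t:|\alpha(t)|\ge1\text{ for }\alpha>0\}.$$

This set is defined in Ω_w by finitely many inequalities of the forms |u_α| ≤ |ϖ|^c and |α(t)| ≥ |ϖ|^c. It is closed in the analytic group G, because t is bounded when g is. For g ∈ Ω_w⁺ write

$$g=k_1nk_2,\qquad k_1=w_1u^-w_1^{-1}\in P,\quad n=w_1tw_2,\quad k_2=w_2^{-1}u^+w_2\in P.\tag{3.1}$$

Part (i) of the next lemma is Kazhdan's observation [Ka]. In the lemma we abbreviate K(L) to K.

**Lemma 1.**

(i) *The relation ∼ is the graph of a bijection K\G(L)/K ≅ K′\G(L′)/K′. It is compatible with composition of identifications.*

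(ii) *The sets Ω_w⁺ cover G(L). For g as in (3.1),*

$$KgK=k_1\,(K\cap w_1U^-w_1^{-1})(K\cap T)\,n\,(K\cap w_2^{-1}U^+w_2)\,k_2\subset\Omega_w^+ .$$

(iii) *For such g, we have g ∼ g′ if and only if g′ ∈ Ω_w⁺(L′), t ∼ t′ and k_i ≡ k′_i. In particular, g ∼ g′ if all coordinates match.*

*Proof.* Conjugating by t_a, we may take a = 0.

(i) By existence and uniqueness in the Cartan decomposition, it suffices to show that k₁tk₂ = t implies k′₁t′k′₂ ∈ K′t′K′. Here k₁ lies in G(O_L)∩tG(O_L)t⁻¹. This group is generated by T(O_L) and the root elements x_α(c) with c and c/α(t) integral. Replacing each generator by a matching one gives h ≡ k₁ with t′⁻¹ht′ ≡ k₂⁻¹. Since K′ is normal in G(O_{L′}), the claim follows.

(ii) Write g = h₁th₂ with h_i ∈ G(O_L) and t ∈ T⁺. The Weyl translates of the big cell cover G over the residue field. So h₁ = w₁u⁻b with u⁻ ∈ U⁻(O_L) and b ∈ (TU⁺)(O_L). The element t⁻¹bt is integral, so similarly t⁻¹bth₂ = b⁻u⁺w₂ with integral factors. Since tb⁻t⁻¹ is integral, g ∈ Ω_w⁺. The same two contraction properties of t, together with the Iwahori factorization of K, give KtK = (K∩U⁻)(K∩T)t(K∩U⁺).

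Part (iii) follows from (i) and (ii). ∎

## 4. Matching points of the two curves

We use the following facts from [FF, Chapter 2]. Let A = W_O(O_C), and let X = Y/φ^ℤ be the Fargues–Fontaine curve. A classical point y of Y has an algebraically closed residue field C_y. Every element of C_y is a value [δ](y) with δ ∈ C, and we normalize |[δ](y)| = |δ|.

The ideal of y is generated by ξ_y = ϖ−[x], for any x with [x](y) = ϖ. It is also generated by any primitive element of degree one that vanishes at y. Put r(y) = |ϖ(y)| and d(y,z) = |ξ_z(y)|. Then d is an ultrametric, and d(y,z) = max(r(y),r(z)) if r(y) ≠ r(z). The C-points of Div¹ are the φ-orbits of classical points.

For |c| = r < 1 and |ε| = r^s, put

$$A_r=A[\varpi/[c]]=A[u]/([c]u-\varpi).$$

Since s ≤ m, the element ϖ^m vanishes in A_r/[ε]. So the isomorphism A/ϖ^m ≅ A′/ϖ′^m induces A_r/[ε] ≅ A′_r/[ε]. We call elements with the same image *congruent*.

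If r(y) = r, the kernel of A_r → O_{C_y} is generated by ζ_y = ξ_y/[c]. This is a nonzerodivisor modulo [ε], because O_{C_y} has no [ε]-torsion.

Call (y,y′) a *matched pair* if r(y) = r(y′) = r and the two kernels have congruent generators. With x as above, this is equivalent to

$$|\varpi'-[x](y')|\le |x|^{1+s}.\tag{4.1}$$

Necessity is clear. Conversely, put j = ⌈s⌉. By (4.1), the element ξ′ = ϖ′−[x]−ϖ′^j[b] vanishes at y′ for some b with |b| ≤ |x|^{1+s−j}. It is primitive of degree one. For *every* radius r₁ we have

$$r_1^{\,j}|x|^{1+s-j}\le r_1^{\,s}\max(r_1,|x|).$$

Hence ξ_y/[c₁] and ξ′/[c₁] are congruent elements of A_{r₁} and A′_{r₁}, where |c₁| = max(r₁,|x|). We call (ξ_y,ξ′) an *equation* of the pair.

A matched pair identifies C_y with C_{y′} in the sense of §3, by the rule [δ](y) ∼ [δ](y′). Under this identification ϖ ∼ ϖ′.

A matched pair (z,z′) with equation (ξ,ξ′) is *compatible* with (y,y′) if ξ(y) ∼ ξ′(y′). In that case d(y,z) = d(y′,z′). If r(y) ≠ r(z), compatibility is automatic, because ξ/[c₁] and ξ′/[c₁] take congruent unit values. If r(y) = r(z), it can be tested with any congruent generators ζ_z, ζ′_z, because two choices differ by congruent units.

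These notions are symmetric in F and F′, transitive for three fields, and invariant under φ and under extension of C.

A *matched family* is a set of pairwise compatible matched pairs (y_i,y′_i), with finitely many of each radius. A *partner* of y is a point y′ such that (y,y′) is matched and compatible with the family. Put

$$\rho(y)=\min\big(r(y),\ \min_i d(y,y_i)\big).$$

**Lemma 2.** *Compatibility is symmetric. The partners of y, over C and all its extensions, form a closed disc of radius r(y)^sρ(y) about a C-point.*

*Proof.* Only pairs of one fixed radius r matter. Suppose (z,z′) is compatible with (y₁,y′₁). For suitable δ, β ∈ O_C we can write

$$\zeta_z=h\,\zeta_{y_1}+[\delta],\qquad \zeta'_z=h'\zeta'_{y_1}+[\delta](1+[\varepsilon\beta]).\tag{4.2}$$

Since ζ_{y₁} is a nonzerodivisor modulo [ε], the elements h and h′ are congruent.

If δ = 0, the two pairs are equal. Otherwise evaluate (4.2) at z and z′. Symmetry of d gives |h(z)| = 1, so ζ_{y₁}(z) ∼ ζ′_{y₁}(z′). This proves symmetry.

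If no member of the family has radius r(y), the second assertion is (4.1). Otherwise let y₁ be a nearest member of that radius. Suppose (y,y′) is compatible with (y₁,y′₁), and let z be any other member of that radius. Then

$$|\zeta_z(y)|\ge\max(|\zeta_{y_1}(y)|,|\delta|).$$

So there is no cancellation in (4.2) at y, and ζ_z(y) ∼ ζ′_z(y′). Thus only compatibility with y₁ has to be imposed.

Let (ξ,ξ′) be an equation of (y₁,y′₁), and write ξ(y) = [η](y). The condition on y′ is

$$|(\xi'-[\eta])(y')|\le r^s|\eta|,$$

and it implies that (y,y′) is matched. Since ξ′−[η] is primitive of degree one and |η| = ρ(y), this is the asserted disc. ∎

For a finite set I put B_I = (Div¹)^I. Let Z_I ⊂ B_I×B′_I consist of the pairs of tuples that lift pointwise to φ-stable matched families. Lifts of equal radius are unique up to a simultaneous power of φ. So the two ℤ-torsors of lifts are identified over Z_I, and hence so are unramified local systems.

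**Lemma 3.** *The subfunctor Z_I is closed. The map Z_{I⊔{0}} → Z_I×Div¹ is proper and acyclic. Hence pr: Z_I → B_I and pr′: Z_I → B′_I are acyclic. For G-valued points of two matched families of untilts, the condition g ∼ g′ is closed.*

*Proof.* After a v-cover, any given function on an untilt has the form [δ]. Then (4.1), compatibility, and the conditions of Lemma 1(iii) become non-strict inequalities between continuous absolute values. This proves the closedness assertions. Properness follows because Div¹ is proper [FS, II.1.21].

By (A3) and Lemma 2, it remains to show that a disc D = {y : |ξ_z(y)| ≤ |η|} with 0 < |η| < r(z) is acyclic. Let N(R,R⁺) = W_O(R°). Send b ∈ N to the untilt defined by ξ_z+[η]b.

This is a surjection N → D, because W_O(R°) surjects onto the power-bounded elements of every untilt. Two elements b, b₁ have the same image exactly when b₁−b is a multiple of ξ_z+[η]b. So the Čech terms are powers of N. The homotopy b ↦ [c]b contracts N, and (A1) and (A2) finish the proof. ∎

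## 5. Balls of maps to G

This section concerns a single curve.

A *monomial* is a finite product [c]θϖⁿ∏ξ_z^{n_z} with θ ∈ A^×. By the factorization of primitive elements [FF, Théorème 2.4.1], every finite Teichmüller sum is a monomial. So holomorphic functions on a rational subset of Y are uniform limits of monomials.

We also use that a family of meromorphic functions which is pointwise bounded near its polar divisor is holomorphic. Indeed, the numerator vanishes at every point of each degree-one divisor, and these divisors are perfectoid, hence reduced.

### Covers indexed by a graph

Let Σ be a finite set of classical points of X, with preimages y_i in Y. Add a formal point y₀ with d(y,y₀) = r(y). The closed discs of radius ρ < 1 about the y_i, with ρ > 0 for i = 0, form a tree. Its leaves are the y_i with i ≠ 0.

Let τ(y) be the smallest of these discs containing y. It has radius ρ(y). We have τ(y) = τ(z) exactly when d(y,y_i) = d(z,y_i) for all i.

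The quotient of the tree by φ is a finite graph. Subdivide it into a simplicial graph. For closed edges e and non-leaf vertices v, put U_e = τ⁻¹(e) and U_v = τ⁻¹(v). These are rational subsets: closed discs or annuli with finitely many open discs removed. The U_e cover X, and distinct edges meeting at v intersect exactly in U_v.

Suppose f is meromorphic with divisor supported in Σ. On U_e, it agrees to arbitrarily high relative precision with a monomial having no zero or pole in U_e∖Σ. So |f| has the form cρⁿ on each edge.

Fix a finite set Φ of regular functions on G that contains an equation of the complement of each Ω_w and numerators of all its coordinates. Let g: X ⇢ G be meromorphic. Say that Σ is *ample for g* if it contains the poles of g and the zeros of every nonzero f(g) with f ∈ Φ.

In that case, by Lemma 1(ii), a further finite subdivision gives

$$g(U_e\smallsetminus\Sigma)\subset\Omega^+_{w(e)}\quad\text{for some }w(e).$$

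We call such a cover *adapted* to g.

For S over C, let 𝒦(U)(S) be the group of holomorphic maps h: U_S → G with h(y) ∈ K(C_y) pointwise. Since H⁰(X_S,𝒪) consists of the continuous F-valued functions on S [FS, II.2.5], we have 𝒦(X) = K.

**Lemma 4.** *Let h_{v,e} ∈ 𝒦(U_v)(S) be given for all incident v, e. Then v-locally on S there are h_e ∈ 𝒦(U_e) and h_v ∈ 𝒦(U_v) with h_{v,e} = h_v⁻¹h_e. For S = Spa C, no cover is needed.*

*Proof.* **Step 1: the additive problem over C.** Put val f = log|f|/log|ϖ|. Fix s₁ ∈ ℝ and functions f_{v,e} on U_v with val ≥ s₁. We show that f_{v,e} = f_e−f_v for functions with val ≥ s₁.

Since H¹(X,𝒪) = 0, there is a solution without bounds. Pull it back to Y. The function μ = min(s₁, val f_e) is well defined and continuous. We use the following maximum principle, which does not require φ-invariance.

*If μ attains a minimum σ < s₁, then μ is constant.*

To prove it, replace the f_e by monomials without changing μ, and add their zeros in U_e to the tree. Then μ factors through the tree. Each non-leaf point of the tree defines a Gauss norm, the generic absolute value on that disc, and these norms vary continuously. So near a non-leaf point where μ = σ, the function μ is the Gauss valuation of a single monomial f.

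The outgoing slopes of each log|ξ_z|, and of log|ϖ|, sum to zero. The same is therefore true of log|f|−σ log|ϖ|. This function has a local maximum at the point, so it is locally constant. Also, μ is locally constant at any leaf where μ < s₁. Since the tree is connected, the principle follows.

Our μ attains its minimum σ, because X is compact. Suppose σ < s₁, so that μ is constant. On a short interval of discs centred at y₀ we have f_e = [c]ϖⁿ(1+h) with |h| < 1. Constancy forces |c| = 1 and σ = n.

Apply the principle to the functions f_e−[c]ϖⁿ. It shows that they have val > n everywhere. Applying φ gives |c^q−c| < 1, so we may take c ∈ 𝔽_q. Subtracting the constant [c]ϖⁿ ∈ F from all f_e and f_v now raises the minimum. Every minimum below s₁ is an integer, so finitely many subtractions suffice.

**Step 2: the problem for G over C.** For s₁ ≥ s, the group G_{a,s₁}/G_{a,s₁+s} is abelian, with additive coordinates u_α and t_i−1. By Step 1, data with values in G_{a,s₁} can be corrected by elements of G_{a,s₁} to data with values in G_{a,s₁+s}. The product of the successive corrections converges.

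**Step 3: families.** The h_{v,e} define a G-bundle on X_S that is trivial at all geometric points. It is therefore v-locally trivial [FS, III.2.4]. So we may assume that a solution (h_e,h_v) with values in G exists.

By Step 2, at each point of S there is γ ∈ G(F) such that all γh_e and γh_v take values in G_{a,s} on that fibre. Choose 0 < s₀ < s with G(F)_{a,s₀} = K. By compactness, these functions take values in G_{a,s₀} over a neighbourhood of the point.

At any point of that neighbourhood, the further constant supplied by Step 2 lies in G(F)_{a,s₀} = K. So no further correction is needed, and (γh_e,γh_v) is a solution over the neighbourhood. ∎

Let g₀: X ⇢ G be meromorphic. Let Ball(g₀)(S) be the set of meromorphic maps g: X_S ⇢ G that, away from the poles of g₀, are holomorphic and satisfy

$$g(y)\in K(C_y)\,g_0(y)\,K(C_y)$$

pointwise. By boundedness and closedness, enlarging the finite set of excluded points does not change this sheaf. Define Ball(g₀|_U) in the same way.

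**Proposition 5.** *Let U be a member U_e or U_v of a cover adapted to g₀. Then 𝒦(U)²(S) acts transitively on Ball(g₀|_U)(S), and the stabilizer H(U) of g₀ is acyclic. The stack [K\Ball(g₀)/K] is acyclic.*

*Proof.* Write g₀ = k₁nk₂ on U as in (3.1). The k_i are bounded, hence holomorphic.

For g in the ball, apply the factorization in Lemma 1(ii). Its three K-valued factors are regular functions of k₁⁻¹gk₂⁻¹ ∈ Ω_w and n. They are therefore holomorphic away from the possible leaf.

At the leaf, let Δ be the equation of the complement of Ω_w. The ratio Δ(k₁⁻¹gk₂⁻¹)/Δ(n) is meromorphic and within |ϖ|^s of 1, so it is a holomorphic unit. The three factors are thus meromorphic and bounded, hence holomorphic. This proves transitivity. The argument uses only that g₀ is defined on U with values in Ω_w⁺.

Conjugation by k₁ identifies H(U) with the sheaf of holomorphic maps with values in K(C_y)∩nK(C_y)n⁻¹. This condition consists of pointwise upper bounds on the coordinates u_α and t_i−1 of the standard big cell. Multiplying these coordinates by [c], for c ∈ 𝔹, contracts H(U).

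Now consider tuples of local sections g_e, g_v of the ball, together with elements h_{v,e} ∈ 𝒦(U_v)² carrying g_e to g_v. Take their quotient stack by ∏_e𝒦(U_e)²×∏_v𝒦(U_v)². We compute it in two ways.

By Lemma 4, we can normalize all h_{v,e} to 1. So the stack is [K\Ball(g₀)/K].

By transitivity, we can instead normalize all g_e and g_v to g₀. So the stack is also

$$\Big[\ \prod_{(v,e)}H(U_v)\ \Big/\ \Big(\prod_eH(U_e)\times\prod_vH(U_v)\Big)\Big].$$

This is acyclic by (A1). ∎

## 6. A correspondence between shtuka spaces

Let (Σ,Σ′) be a φ-stable matched family, viewed as a finite family on X and X′. Meromorphic maps g, g′ *match over Σ* if

- they are holomorphic outside Σ and Σ′ respectively, and
- g(y) ∼ g′(y′) for every y ∉ Σ and every partner y′, over every extension of C.

Say that Σ *resolves* g if g matches itself over the diagonal family (Σ,Σ), with F′ = F. We record three consequences of Lemma 2 and transitivity.

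**(M1)** If g and g′ match over Σ, then Σ resolves g and Σ′ resolves g′.

**(M2)** It suffices to check matching away from finitely many C-points of X and X′. Indeed, each partner pair outside Σ lies in a product of two discs of positive radius consisting of partner pairs. Off finitely many points of these discs, the values of g and g′ match one fixed double coset. So the maps are bounded there, hence holomorphic, and closedness gives the rest.

**(M3)** If Σ resolves g, and g, g′ match over a larger family, then they match over Σ. Indeed, let (y,y′) be a partner pair for Σ with y′ outside the larger family. Choose a partner y″ of y′ for the larger family. Then g(y) ∼ g(y″) ∼ g′(y′). Now apply (M2).

**Proposition 6.** *If Σ is ample for g, it resolves g. If Σ resolves g, then for every matched family (Σ,Σ′) some g′ matches g over Σ.*

*Proof.* First suppose Σ is ample, and choose an adapted cover. Matching preserves distances, so it identifies the two trees. This gives a cover U′_e of X′, and the partners of points of U_e lie in U′_e.

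Fix e. On U_e, approximate each nonzero w(e)-coordinate of g, to relative precision |ϖ|^s, by a monomial whose additional zeros and poles z lie outside U_e. Extend the matched family to these finitely many z by Lemma 2.

For y ∈ U_e we have d(y,z) ≥ ρ(y), since otherwise τ(z) = τ(y). So ρ(y) is unchanged. By Lemma 2, the disc of partners of y is unchanged too.

In each monomial, replace ϖ by ϖ′, each ξ_z by the other half of an equation of (z,z′), and θ by a unit congruent to it modulo ϖ^m. The new monomials are the coordinates of a meromorphic map g′_e on U′_e. By Lemma 1(iii), g(y) ∼ g′_e(y′) for all partners with y ∈ U_e∖Σ.

For the diagonal family we can use the same monomials on both sides. This shows that Σ resolves g.

For a general family, the maps g′_e for the edges at a vertex v lie pointwise in the same double cosets on U′_v. Let g′_v be one of them. By the transitivity in Proposition 5, there are h_{v,e} ∈ 𝒦(U′_v)² carrying g′_e to g′_v. Write h_{v,e} = h_v⁻¹h_e by Lemma 4. Then the maps h_e·g′_e glue to the required g′.

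Finally, if Σ only resolves g, enlarge it to an ample set, extend the family by Lemma 2, and use (M3). ∎

Let Sht_I classify tuples of *legs* x ∈ B_I together with a meromorphic map g: X_S ⇢ G that is holomorphic away from the legs. This is the space of modifications between two trivial G-bundles. It is a G(F)-torsor over an open subfunctor of the Beilinson–Drinfeld Grassmannian Gr_I [FS, III.2.4]. Put

$$M_I=[K\backslash \mathrm{Sht}_I/K].$$

Let ℛ₀ → M_I classify, in addition, a tuple Σ of points of Div¹, of any finite length, that resolves g pointwise.

This map is a v-cover. Indeed, over a quasicompact base S, each f(g) with f ∈ Φ is a section of a line bundle of some degree N. Consider the locus in S×(Div¹)^N where this section vanishes on the sum of the N divisors. It is closed, hence proper over S, and it surjects onto S. Taking these points together with the legs gives a pointwise ample Σ.

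Let ℛ_• be the Čech nerve of ℛ₀ → M_I. Let Γ_j be the quotient by K²×K′² of the sheaf classifying

$$(x,g),\quad (x',g'),\quad (\Sigma_0,\Sigma_0'),\ \dots,\ (\Sigma_j,\Sigma_j')$$

subject to two pointwise conditions:

- all pairs of points, including the legs, form one matched family;
- g and g′ match over each Σ_i.

These stacks form a simplicial v-stack Γ_• over Z_I. By (M1), it maps to ℛ_• and to ℛ′_•.

**Proposition 7.** *At every point of Γ_j, the tuples x, x′ have the same coincidences, and g, g′ have the same Cartan type at corresponding legs. The maps*

$$\Gamma_j\to\mathcal R_j\times_{B_I}Z_I,\qquad \Gamma_j\to\mathcal R'_j\times_{B'_I}Z_I$$

*are acyclic.*

*Proof.* Matching preserves distances to the legs. It also preserves the norm of g(y) in any representation of G over ℤ, up to a fixed power of |ϖ|. So it preserves pole orders in all Weyl modules, and these determine the type.

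By symmetry, we treat only the first map. Choosing the tuples Σ′_i is acyclic by Lemma 3. It remains to treat the choice of g′.

By (M3) and Proposition 6, a choice g′₀ exists at each geometric point. It has poles only at the legs, since it is bounded elsewhere. By Lemma 1(i), the geometric fibre is [K′\Ball(g′₀)/K′]. This is acyclic by Proposition 5. By (A3), it now suffices to show that the sheaf of all matching g′ is proper over any affinoid base S carrying the other data.

*Boundedness.* Embed G as a closed subvariety of a matrix space. The comparison of norms places g′ in a norm-bounded subset of the Banach–Colmez space of a fixed vector bundle on X′_S. Closed norm-bounded subsets are proper over S. This follows from the properness of the projectivized Banach–Colmez space and the contraction by ϖ′ onto the zero section [FS, II.2.16 and its proof].

*Closedness.* Let a family g′ over S be given. Consider the space of partner pairs (y,y′) for the whole family, legs included. By Lemma 3, the pairs outside the family with g(y) ≁ g′(y′) form an open subset.

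Since the family resolves g, this subset is the preimage of a subset of Div′¹×S. That subset is open, because the space of partner pairs is proper and surjective over Div′¹×S. Its image in S is open, because Div′¹ is cohomologically smooth and proper. By (M2) and (M3), this image is exactly the locus where matching fails. ∎

Write D⁺(Γ_•) for the category of cartesian complexes. By v-descent and Proposition 7, pullback

$$D^+(M_I\times_{B_I}S)\longrightarrow D^+(\Gamma_\bullet\times_{Z_I}S)\tag{6.1}$$

is fully faithful for every S → Z_I. By Lemma 3, so is 𝗉\*: D⁺(M_I) → D⁺(Γ_•). The same holds for F′, with pullback 𝗉′\*.

## 7. Comparing the Satake sheaves

Geometric Satake [FS, Chapter VI] attaches a sheaf 𝒮_V on the local Hecke stack to each representation V of Ĝ^I over 𝔬. It is relatively perverse and universally locally acyclic (ULA) over B_I. The construction is compatible with permutations of the legs and with restriction to diagonals.

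For a tuple λ of dominant coweights, let 𝒮_λ be the fusion product of the standard perverse sheaves [FS, VI.7.5]. It corresponds to a lattice V_λ in the irreducible representation of highest weight λ. On its open stratum, of relative dimension d, it equals Λ\[d](d/2).

We also allow a set J of *spectator* legs. Let M_{I,J} ⊂ M_{I⊔J} be the locus where no leg in I meets a leg in J. Pull 𝒮_V back to it using only the legs in I.

Stratify M_{I,J} by the coincidences and types of the legs in I. For a stratum σ, let d_σ be the relative dimension of the corresponding stratum of Gr_I. Let c_σ be |I| minus the number of distinct legs in I. Let M_λ be the stratum of distinct legs of type λ.

Everything in Lemmas 8 and 9 also holds, with the same proof, after imposing conditions on the positions and types of the spectators.

**Lemma 8.** *Let ℱ be a bounded complex on M_{I,J} whose stalks on each stratum vanish in every degree where those of 𝒮_λ do. Let j denote the inclusion of M_λ. Then*

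$$\mathrm{Hom}(\mathcal F,\mathcal S_V)=\mathrm{Hom}(j_!j^*\mathcal F,\mathcal S_V).$$

*In particular, Hom(𝒮_λ,𝒮_V) is the module of locally constant functions from M_λ to Hom_{Ĝ^I}(V_λ⊗Λ, V⊗Λ).*

*Proof.* The relative Verdier dual of 𝒮_V is again relatively perverse. The base B_I is smooth of dimension |I|, and the stratum σ of Gr_I is smooth of dimension d_σ+|I|−c_σ. By duality, i_σ^!𝒮_V lies in degrees ≥ −d_σ+2c_σ.

This computation involves only sheaves that are ULA over Spd k, so it commutes with base change [FS, §IV.2]. It therefore holds on M_{I,J}, which is étale over [K\\(Gr_I×Gr_J)].

Let σ ≠ λ. If c_σ = 0, the standard sheaf 𝒮_λ has stalks in degrees ≤ −d_σ−2. If c_σ > 0, it has stalks in degrees ≤ −d_σ. In both cases RHom(i_{σ!}i_σ^*ℱ,𝒮_V) lies in degrees ≥ 2. This proves the first assertion.

For the second, the lowest cohomology sheaf of j^!𝒮_V, suitably twisted, is the constant sheaf Hom_{Ĝ^I}(V_λ⊗Λ,V⊗Λ), by geometric Satake. ∎

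**Lemma 9.** *There is a unique morphism α_λ: 𝗉′\*𝒮′_λ → 𝗉\*𝒮_λ that is the identity over the open stratum. It is an isomorphism.*

*Proof.* On each stratum, the cohomology sheaves of 𝒮′_λ come from unramified local systems on the base. This is because standard sheaves and their convolutions extend to ULA sheaves over Spd O′, and ULA sheaves are locally constant on Schubert cells [FS, VI.6.5, VI.7.5, §VI.8].

By Proposition 7, corresponding strata have the same preimage in Γ_•. Unramified local systems correspond over Z_I. The essential image of 𝗉\* is closed under extensions, so 𝗉′\*𝒮′_λ = 𝗉\*ℱ for some ℱ.

This ℱ satisfies the stalk bounds used in the proof of Lemma 8. That proof gives existence and uniqueness. Exchanging F and F′ gives an inverse. ∎

By uniqueness, the α_λ are compatible as Λ = 𝔬/ℓⁿ varies. We now work with compatible systems of morphisms and invert ℓ. The representation category becomes semisimple, so the α_λ extend to isomorphisms α_V natural in V.

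It remains to compare α_V with restriction to the diagonal Δ where all legs in I coincide.

**Proposition 10.** *There is an automorphism ω_V of the Ĝ-representation V[1/ℓ] such that*

$$\alpha_V|_\Delta=\mathcal S(\omega_V)\circ\alpha_{V|\hat G}.$$

*For V = V_λ, it acts on the Ĝ-invariants by a scalar.*

*Proof.* By full faithfulness and Lemma 8, the automorphism α_V|_Δ∘α_{V|Ĝ}⁻¹ is given by continuous functions

$$\omega^\nu:M_\nu\to \mathrm{GL}\big(\mathrm{Hom}_{\hat G}(V_\nu,V)[1/\ell]\big),$$

one for each dominant coweight ν. Here M_ν classifies a leg x, some spectators, and a map g of type ν at x.

By uniqueness in Lemma 9, the value of ω^ν does not change if we repeat a spectator or add one where g is holomorphic. So the value depends only on (x,g), and g can be any meromorphic map of type ν at x.

**The function ω^ν is constant.** Write g = h₁ν(f)h₂, where f is a rational function with a simple zero at x and h_i ∈ G(𝒪_{X,x}). Here 𝒪_{X,x} is the algebraic local ring. By the factorization of sections of 𝒪(d) [FF, Théorème 6.2.1], the group G(𝒪_{X,x}) is generated by two kinds of elements:

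- root elements x_α(f₁), with f₁ a section of 𝒪(D) for a divisor D > 0 avoiding x;
- elements χ(t₁/t₂), with χ a cocharacter and t₁, t₂ sections of 𝒪(1) that do not vanish at x.

The sections of 𝒪(1) form an open perfectoid disc [FS, II.2.2]. Those vanishing at x form a closed set of C-points, whose complement is connected. The space of sections of 𝒪(D) is connected, being the image of a product of such discs under multiplication.

So each generator can be joined to 1 in a connected family that is regular at x and has poles only at spectators. Hence ω^ν(x,g) = ω^ν(x,ν(f)). Any two geometric points of Div¹ agree after a field extension, so ω^ν is constant. This defines ω_V, naturally in V.

**The automorphisms ω form a tensor structure.** Take irreducible V₁, …, V_N and restrict α_{V₁⊠⋯⊠V_N} to the locus x₁ = x₂. We claim that the restriction is

$$\mathcal S(\omega_{V_1\boxtimes V_2}\boxtimes 1)\circ\alpha_{(V_1\otimes V_2)\boxtimes V_3\boxtimes\cdots\boxtimes V_N}.$$

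By Lemma 8, it suffices to check this where x₃, …, x_N are distinct from each other and from x₁, x₂, and have maximal type. There they contribute only a shift and a twist, so they can be treated as spectators. The claim then follows from uniqueness in Lemma 9.

Restricting further to Δ gives

$$\omega_{V_1\boxtimes\cdots\boxtimes V_N}=(\omega_{V_1\boxtimes V_2}\otimes1)\circ\omega_{(V_1\otimes V_2)\boxtimes V_3\boxtimes\cdots\boxtimes V_N}.\tag{7.1}$$

The construction is also invariant under permutations of the legs. Thus the ω_{V₁⊠V₂} form a symmetric monoidal structure on the identity functor of Rep Ĝ.

**This structure is trivial.** Over $\overline{\mathbb Q}_\ell$, Tannakian duality shows that the resulting tensor functor comes from an automorphism of Ĝ. The automorphism fixes every irreducible class, so it is inner. The functor is therefore monoidally isomorphic to the identity.

Such an isomorphism is a system of nonzero scalars c_ν. By (7.1), ω_{V_λ} acts on the ν-isotypic part by c_ν/∏_i c_{λ_i}. Taking ν = 0 proves the proposition. ∎

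## 8. Proofs of the theorems

### Cohomology and excursion operators

Let f: M_I → B_I be the projection. It factors through a map M_I → B_I×[∗/K], which is representable on the support of 𝒮_V. Let ℒ_V be the K-coinvariants of the compactly supported direct image of the relative Verdier dual of 𝒮_V. Its formation commutes with base change.

Since 𝒮_V is ULA, duality [FS, §IV.2] gives, for S → B_I and 𝒜 ∈ D⁺(S),

$$R\mathrm{Hom}(\mathcal L_V|_S,\mathcal A)=R\Gamma(M_I\times_{B_I}S,\ \mathcal S_V\otimes f^*\mathcal A).$$

For S over Z_I, the right side can be computed on Γ_•, by (6.1). So for V = V_λ, Lemma 9 and the Yoneda lemma give an isomorphism

$$\beta_V:\ \mathrm{pr}^*\mathcal L_V\cong \mathrm{pr}'^*\mathcal L'_V\quad\text{on }Z_I.\tag{8.1}$$

We recall how ℒ_V computes parameters. The dual of 𝒮_V is the pullback of 𝒮_{V^∨} under g ↦ g⁻¹ [FS, VI.8.2]. This inversion preserves matching. Up to it, ℒ_V is the K-invariant part of the Hecke transform T_{V^∨}(c-Ind_K^{G(F)}Λ), restricted to the trivial bundle.

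By [FS, IX.2.3], the degree-zero cohomology sheaf of ℒ_V comes from a smooth representation H_V of W_F^I. For trivial V, this is the Hecke algebra ℋ(G(F),K) over Λ.

Take Ĝ-maps v: 1 → V and v\*: V → 1, and γ ∈ W_F^I. The *excursion operator* is the composite

$$H_{\mathbf 1}\xrightarrow{\ v^*\ }H_V\xrightarrow{\ \gamma\ }H_V\xrightarrow{\ v\ }H_{\mathbf 1}.$$

It is multiplication by a central element z of the Hecke algebra over 𝔬. The scalars by which these elements act on π^K are the values of the conjugation-invariant functions on tuples of elements φ_π(γ_i). They determine φ_π up to conjugacy [FS, §§VIII.3–4, IX.4–5].

After inverting ℓ, the operators with V = V_λ span all excursion operators. The Hecke algebra over 𝔬 is free. So it suffices to prove linear identities for these operators modulo ℓⁿ for all n, up to a power of ℓ independent of n. The identities then hold integrally, and apply to both coefficient fields.

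### Proof of Theorem A

Take F′ = F. Choose a geometric point of B_I whose legs y_i have radii in distinct φ-orbits. By Lemma 2, the fibre of pr over it is the product of the discs

$$D_i=\{y:\ d(y,y_i)\le r(y_i)^{1+s}\}.$$

By (8.1), the sheaf attached to H_V is constant on this product. We compute the monodromy of D_i.

Let L/F be finite Galois, with inertia group G₀ of order e. Let z₀ be a point above y_i in the G₀-cover Y_L → Y. The element ξ_{y_i} is a unit times ∏_{σ∈G₀}ξ_{σz₀}, and d(σz₀,z₀) = |σϖ_L−ϖ_L|.

Put i(σ) = v_L(σϖ_L−ϖ_L). Suppose the distance from z to the orbit of z₀ has v_L-valuation u+1, with u ≥ 0. Herbrand's formula gives

$$v_L(\xi_{y_i}(z))=\sum_{\sigma\in G_0}\min(i(\sigma),u+1)=e\big(\psi_{L/F}^{-1}(u)+1\big).\tag{8.2}$$

So the preimage of D_i is the union of the discs of radius |ϖ_L|^{ψ_{L/F}(s)+1} about the points σz₀. These discs are connected, being acyclic. The stabilizer of each is G_{ψ_{L/F}(s)} = Gal(L/F)^s.

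Constancy on D_i therefore implies that 𝓘_F^s, in the i-th factor, acts trivially on H_V. So the excursion operators on π^K depend only on γ modulo (𝓘_F^s)^I.

For γ ∈ 𝓘_F^s, all class functions thus take the same value at φ_π(γ) and at 1. The element φ_π(γ) has p-power order, so it is semisimple. Hence it equals 1.

Finally, if π has depth r, it has vectors fixed by some G(F)_{a,r+}. The result then applies to every s > r. ∎

### Proof of Theorem B

Take s = m and a in the interior of the standard alcove. Then K = Iw_m. By the preceding proof, H_V and H′_V are representations of (W_F/𝓘_F^m)^I and (W_{F′}/𝓘_{F′}^m)^I.

**Step 1: the Weil groups.** We show that, for one leg, the two torsors under these groups are identified over Z through Del.

Recall Deligne's construction [De, §§1–3]. Let L/F be finite Galois with Gal(L/F)^m = 1, and put ψ = ψ_{L/F}. Over its maximal unramified subfield, L is generated by a root ϖ_L of an Eisenstein polynomial

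$$Q=t^e+\varpi\sum a_it^i.$$

The field L′ is defined by Q′ = t^e+ϖ′∑a′_it^i, where a′_i corresponds to a_i modulo ϖ^m. Automorphisms σ, σ′ correspond when they agree on residue fields and σϖ_L/ϖ_L corresponds to σ′ϖ_{L′}/ϖ_{L′} modulo ϖ_L^{ψ(m)}.

Let (y,y′) be matched, and let ι: L → C_y be an F-embedding. The identification of residue fields transfers ι on the unramified subfield. Choose b ∈ C_{y′} with b ∼ ι(ϖ_L). Then |Q′(b)| ≤ |ϖ|^{m+1}.

By the calculation (8.2), exactly one root of Q′ lies within |ϖ_L|^{ψ(m)+1} of b. It defines an embedding ι′: L′ → C_{y′}. The description of σ′ gives (ισ)′ = ι′σ′.

The graph of ι ↦ ι′ is closed, as in Lemma 3. It is also open, since its finitely many Galois translates partition the product of the two covers. So it is an isomorphism of finite étale torsors over Z, compatible with the identification of unramified torsors.

Since Z is connected, there are only finitely many such isomorphisms for each L. We can therefore choose them compatibly in L. Together with the identification of ℤ-torsors, this gives the claim. For several legs we take products.

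Pullback from smooth W_F^I-representations to B_I is fully faithful [FS, §IV.7]. So is pullback from B_I to Z_I, by Lemma 3. Thus (8.1) gives an isomorphism β_V: H_V → H′_V that is equivariant through Del.

**Step 2: the Hecke algebras.** For trivial V, the support of 𝒮_V consists of the constant maps g ∈ G(F). The map β₁ sends the probability measure on KgK to the one on K′g′K′, where g ∼ g′.

Write g = i₁wλ(ϖ)i₂, with i_j ∈ Iw and w a Weyl representative in G(ℤ). Ganapathy's isomorphism sends its double coset to that of i′₁wλ(ϖ′)i′₂, where i_j and i′_j have corresponding affine root and torus coordinates modulo ϖ^m. Such elements are congruent in P in the sense of §3, and ϖ ∼ ϖ′. So the two elements match. Corresponding double cosets contain the same number of cosets. Hence β₁ = Kaz.

**Step 3: the excursion operators.** By Proposition 10, on the diagonal β_V commutes with the maps induced by v and v\* up to one nonzero scalar. The scalar is the same for both maps, so it disappears after rescaling β_V. By Step 1, β_V also intertwines γ with Del(γ). Therefore

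$$\mathrm{Kaz}(z_{V,v,v^*,\gamma})=z'_{V,v,v^*,\mathrm{Del}(\gamma)}.$$

The modules π^K and π′^{K′} are identified through Kaz. So all excursion operators have the same eigenvalues on them. Hence φ_π and φ_{π′}∘Del are conjugate. ∎

### Proof of Corollary C

For finite E/F, [Ta, Lemma 2.1] says that under the stated bound, Deligne's isomorphism attached to the norm is induced by the inclusion W_E ⊂ W_F. So Theorem B gives the result.

For infinite E/F, apply that lemma to the finite subextensions E_n/F, which satisfy i(E_n/F) ≥ i(E/F). By transitivity of Deligne's isomorphisms, it remains to compare L with E_n on any fixed finite Galois extension F₁/F, for large n.

Wintenberger's construction [Wi, §§2–3] identifies the truncations of the field of norms of F₁E with those of F₁E_n, Galois-equivariantly, at any fixed level once n is large. So Deligne's isomorphism is again induced by W_L ≅ W_E ⊂ W_F, and Theorem B applies. ∎
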